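\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ot}{\mathcal{O}_2}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\gen}[1]{\langle #1 \rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}
\title{Noncommutative Computable Gelfand Duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the primitive ideal space gives a computable duality between nuclear, stable, $\Ot$-stable $C^*$ algebras and locally compact sober spaces. Computable presentations of the algebras correspond to overt, computably locally compact presentations of the spaces, and computable homeomorphisms lift to computable isomorphisms. It follows that Kirchberg's $\Ot$-embedding theorem is effective for every nuclear $C^*$ algebra. We show that it is not effective for exact ones.
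\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Gelfand duality recovers a commutative $C^*$ algebra from its spectrum. Burton et al.\ \cite{BEF} showed that the recovery is effective: if $X$ is compact and metrizable and $C(X)$ is computably presentable, then $X$ has a computably compact presentation. For a noncommutative separable algebra $A$, the role of the spectrum is played by the primitive ideal space $\Prim(A)$, which is locally compact and sober but need not be Hausdorff. Kirchberg found a class of algebras for which this space is again a complete invariant. Let $\E=\Ot\otimes\K$ be the stabilized Cuntz algebra, and call $A$ \emph{$\E$-stable} if $A\cong A\otimes\E$. Two separable nuclear $\E$-stable algebras are isomorphic exactly when their primitive ideal spaces are homeomorphic (see \cite{Gabe}). Our main result is that this noncommutative duality is computable.

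\begin{theorem}\label{thm:main}\mbox{ }
\begin{enumerate}
\item A c.e.\ presentation $A^\#$ of any $C^*$ algebra induces a computably locally compact presentation $\Prim(A^\#)$ of $\Prim(A)$. The latter is overt if and only if $A^\#$ is computable.
\item Every computably locally compact presentation of a sober space is computably homeomorphic to $\Prim(A^\#)$ for some c.e.\ presentation $A^\#$ of a nuclear $\E$-stable $C^*$ algebra.
\item If $A^\#$ and $B^\#$ are c.e.\ presentations of nuclear $\E$-stable $C^*$ algebras, then every computable homeomorphism from $\Prim(A^\#)$ to $\Prim(B^\#)$ is induced by a computable isomorphism from $A^\#$ to $B^\#$.
\end{enumerate}
\end{theorem}

Precise definitions are in Section \ref{sec:back}. Informally, a presentation of an algebra is c.e.\ if its norm can be approximated from above. A space is computably locally compact if one can list the finite covers of its basic compact sets by basic open sets, and it is overt if one can list its nonempty basic open sets. \emph{The theorem therefore determines which spaces are primitive ideal spaces of computable $C^*$ algebras, and it classifies the computable presentations of nuclear $\E$-stable algebras up to computable isomorphism.} The proof is uniform and needs no information about a unit.

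The duality extends to morphisms. A $*$-homomorphism is \emph{computable on ideals} if its effect on ideal lattices can be approximated from both sides.

\begin{theorem}\label{thm:mor}
Suppose $A^\#$ and $B^\#$ are c.e.\ presentations, $A$ is nuclear, and $B$ is $\E$-stable. A $*$-homomorphism $\phi:A\to B$ is approximately unitarily equivalent to a computable one if and only if $\phi$ is computable on ideals.
\end{theorem}

In Section \ref{sec:appl} we deduce that every computable presentation of a unital nuclear $C^*$ algebra embeds computably into $\Ot$, with a computable conditional expectation. Classically, every separable exact algebra embeds into $\Ot$, but we construct a computable presentation of an exact algebra with no computable embedding. We also find a compact metrizable $X$ for which $C(X)\otimes\E$ is computably presentable and $C(X)$ is not.

These results belong to the program of computable operator algebras begun by Fox \cite{Fox}. In the commutative case, \cite{BEF} and \cite{Fox} treat objects, and McNicholl \cite{McN} treats isomorphisms. Effective classification theorems are known for UHF algebras \cite{UHF} and AF algebras \cite{AF}. The closest earlier work is by Eagle, Goldbring, McNicholl, and Miller \cite{EffNuc}. They prove that the Cuntz algebras $\mathcal O_n$ are computably categorical, and that $A\otimes\Ot$ is computably isomorphic to $\Ot$ when $A$ is computable, simple, unital, and nuclear. This is essentially Theorem \ref{thm:main}(3) for the one-point space. They also obtain computable embeddings with expectation for simple algebras, commutative algebras, and certain group algebras.

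The proof of Theorem \ref{thm:mor} does not retrace the classical classification. We apply Gabe's uniqueness theorem \cite{Gabe} as a black box inside a universal $C^*$ algebra. Norms in that algebra can be approximated from above, so a search finds the quantitative form of uniqueness that we need. The computability of such upper bounds is due to Fritz, Netzer, and Thom \cite{FNT} for group algebras and to Fox \cite{Fox} in general.

For Theorem \ref{thm:main}(2) we follow Harnisch and Kirchberg \cite{HK}, who use Michael selection and a Pimsner algebra to pass from a suitable map $P\to X$, with $P$ locally compact and Polish, to an algebra with primitive ideal space $X$. Their theorem takes the map as a hypothesis, so we must compute one from the covering relation of $X$, along with the selections. Relative to an oracle, our construction also gives the classical existence statement asked for in \cite[Problem LXXI]{STW}, whose coherent case was announced by Ioffe and Kirchberg \cite{Kir11}. Our subject here is the effective statement.

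Section \ref{sec:back} fixes definitions. Sections \ref{sec:cl} and \ref{sec:comp} contain the classical and the computability-theoretic preliminaries. Theorem \ref{thm:mor} is proved in Section \ref{sec:mor} and Theorem \ref{thm:main} in Section \ref{sec:main}. Applications are in Section \ref{sec:appl}, and Section \ref{sec:concl} closes with two questions.

\section{Background}\label{sec:back}

All $C^*$ algebras considered are separable, apart from multiplier algebras and algebras of operators on Hilbert modules. Ideals are closed and two-sided, and $\gen{S}$ is the ideal generated by $S$. Compact spaces need not be Hausdorff. We write $e$ for the projection $1\otimes e_{00}\in\E$.

We use the framework of \cite{Fox}. A \emph{presentation} $A^\#$ of $A$ is a sequence of \emph{special points} that generates $A$. Its \emph{rational vectors} are the values at the special points of $*$-polynomials over $\Q(i)$ without constant term. The presentation is \emph{c.e.}\ if the relation $\norm{a}<r$ between rational vectors and rational numbers is c.e. It is \emph{computable} if the relation $\norm a>r$ is c.e.\ as well. A vector is \emph{computable} if it can be effectively approximated by rational vectors to any precision. A bounded linear map is \emph{computable} if it sends the rational vectors to uniformly computable vectors. We use the following facts freely.

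\begin{enumerate}
\item[(F1)] Given a sequence of generators and a c.e.\ set of relations $\norm{f}\le r$, with $f$ a rational $*$-polynomial and $r$ rational, that includes a bound for each generator, the universal $C^*$ algebra is c.e.\ presented by its generators, uniformly \cite[Theorem 3.3]{Fox}. A c.e.\ presentation of a simple algebra is computable \cite[Theorem 3.14]{Fox}.
\item[(F2)] In a c.e.\ presentation, the relation $\norm x<r$ is c.e.\ for computable vectors $x$. So a computable sequence is a c.e.\ presentation of the subalgebra it generates, and a computable injective $*$-homomorphism can be inverted on its range by search. By Weierstrass approximation, $g(x^*x)$ is computable when $x$ and $g$ are computable and $g(0)=0$.
\item[(F3)] If $A^\#$ and $B^\#$ are c.e., then the tensors of their rational vectors form a c.e.\ presentation of $A\otimes_{\max}B$, uniformly. Indeed, this algebra is generated by the products $ab$ in the universal algebra generated by commuting copies of $A$ and $B$.
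\end{enumerate}
In particular, the usual generators give computable presentations of $\Ot$ and $\E$.

A space is \emph{sober} if every completely prime filter of open sets is the neighborhood filter of exactly one point. Equivalently, every irreducible closed set is the closure of exactly one point. An order isomorphism between the topologies of two sober spaces is induced by a unique homeomorphism.

A \emph{presentation} of a space $X$ is a sequence of \emph{basic pairs} $(U_n,K_n)$, with $U_n$ open, $K_n$ compact, and $U_n\subseteq K_n$, such that whenever $V$ is open and $x\in V$ there is an $n$ with $x\in U_n$ and $K_n\subseteq V$. It is \emph{computably locally compact} if the \emph{covering relation}
\[
\Big\{(n,F)\ :\ F\subseteq\N\text{ is finite and }K_n\subseteq\bigcup_{m\in F}U_m\Big\}
\]
is c.e. It is \emph{overt} if $\{n:U_n\neq\emptyset\}$ is c.e. These are forms of notions studied by Taylor \cite{Taylor} and Pauly \cite{Pauly}. For example, the open and closed rational balls of a computably compact metric space form an overt, computably locally compact presentation.

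A \emph{c.e.\ open set} is the union of a c.e.\ family of the sets $U_n$. A homeomorphism is \emph{computable} if it and its inverse uniformly carry c.e.\ open sets to c.e.\ open sets. Overtness is preserved by computable homeomorphisms.

We recall some facts about $\Prim(A)$ from \cite[Chapter 3]{Dix}. It is sober, and $I\mapsto U_I=\{J: I\not\subseteq J\}$ is an order isomorphism from the ideals of $A$ onto its open sets. For $a\in A$ and $r>0$, set $[a]_r=(|a|-r)_+$ and
\[
U(a,r)=\{J:\norm{a+J}>r\},\qquad K(a,r)=\{J:\norm{a+J}\ge r\}.
\]
Then $U(a,r)$ is the open set of $\gen{[a]_r}$, and $K(a,r)$ is compact. Since the norm of an element of a nonzero algebra is attained at a primitive ideal,
\begin{equation}\label{eq:cover}
K(a,r)\subseteq U_I\quad\Longleftrightarrow\quad\norm{a+I}<r.
\end{equation}
Since $\E$ is simple and nuclear, $I\mapsto I\otimes\E$ is an order isomorphism between the ideals of $A$ and those of $A\otimes\E$.

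We define $\Prim(A^\#)$ to be the sequence of pairs $(U(a,r),K(a,r))$, where $a$ is a rational vector and $r$ is a positive rational. A $*$-homomorphism $\phi:A\to B$ is \emph{computable on ideals} if both of the relations
\begin{equation}\label{eq:onideals}
K(\phi(a),r)\subseteq U(b,s),\qquad K(b,r)\subseteq U(\phi(a),s)
\end{equation}
are c.e., where $a$ and $b$ range over the rational vectors of $A^\#$ and $B^\#$, and $r,s$ over the positive rationals. These relations depend only on the map $I\mapsto\gen{\phi(I)}$.

By a \emph{unitary over $B$} we mean a finite product of exponentials $\exp(ih)$ with $h\in B$ self-adjoint. It is \emph{rational} if each $h$ has the form $b+b^*$ with $b$ rational. The rational unitaries are dense in the unitaries over $B$, and they induce uniformly computable automorphisms $\Ad u$. We write $\phi\approx\psi$, and say that $\phi,\psi:A\to B$ are \emph{approximately unitarily equivalent}, if $\psi$ is a pointwise limit of maps $\Ad u\circ\phi$ with $u$ a unitary over $B$. For stable $B$, allowing multiplier unitaries gives the same relation. Indeed, the unitary group of the multiplier algebra is then connected \cite{CH}, and each exponential in it is a strict limit of exponentials of elements of $B$.

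\section{Preliminaries from classical analysis}\label{sec:cl}

We rely on two classification results.

\begin{theorem}[{\cite[Theorem 3.23]{Gabe}}]\label{thm:uniq}
Suppose $A$ is nuclear and $B$ is $\E$-stable. If $\phi,\psi:A\to B$ are $*$-homomorphisms and $\gen{\phi(a)}=\gen{\psi(a)}$ for all $a\in A$, then $\phi\approx\psi$.
\end{theorem}

Gabe's statement concerns nuclear $\Ot$-stable maps. Both properties are automatic under our hypotheses, and stability of $B$ turns approximate Murray--von Neumann equivalence into approximate unitary equivalence \cite[Section 3]{Gabe}. It matters for us that $B$ need not be nuclear.

\begin{theorem}[{Kirchberg; \cite[Theorem B]{Gabe}}]\label{thm:class}
If $A$ and $B$ are nuclear and $\E$-stable, then every homeomorphism from $\Prim(A)$ to $\Prim(B)$ is induced by an isomorphism from $A$ to $B$.
\end{theorem}

\begin{lemma}\label{lm:absorb}
If $B$ is $\E$-stable, there are $*$-homomorphisms $\sigma_j:B\otimes\E\to B$ such that $\sigma_j(b\otimes e)\to b$ for every $b\in B$.
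\end{lemma}

\begin{proof}
Since $\Ot\otimes\Ot\cong\Ot$, there is an isomorphism $\theta:\E\otimes\E\to\E$. By Theorem \ref{thm:uniq} and simplicity of $\E$, there are unitaries $u_j$ with $u_j\theta(x\otimes e)u_j^*\to x$ for all $x\in\E$. Write $B=B_0\otimes\E$, and let $\sigma_j=\id_{B_0}\otimes(\Ad u_j\circ\theta)$.
\end{proof}

The next lemma provides witnesses for an inclusion of ideals, with an explicit bound on their norms.

\begin{lemma}\label{lm:witness}
Suppose $B$ is $\E$-stable, $c,d\in B$, and $K(c,r)\subseteq U(d,s)$. For all $t\in(0,s)$ and $\epsilon\in(0,1]$ there is a $w\in B$ with
\[
\norm{w}^2\le\frac{\norm c+1}{s-t}\qquad\text{and}\qquad\norm{w^*[d]_tw-[c]_r}\le\epsilon .
\]
\end{lemma}

\begin{proof}
We have $[c]_r\in\gen{[d]_s}$. The algebra $B$ is purely infinite in the sense of \cite{KR}, so there is a $y\in B$ with $\norm{y^*[d]_sy-[c]_r}\le\epsilon$. Let $g(\lambda)=((\lambda-s)/(\lambda-t))^{1/2}$ for $\lambda\ge s$, and let $g(\lambda)=0$ otherwise. Put $w=g(|d|)y$. Then $w^*[d]_tw=y^*[d]_sy$, and $w^*w\le(s-t)^{-1}y^*[d]_sy$.
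\end{proof}

Our algebras will be Toeplitz--Pimsner algebras. The following lemma is a variant of arguments in \cite{FR,Kum,HK}.

\begin{lemma}\label{lm:toep}
Let $C$ be unital and nuclear. Let $\Theta_j:C\to C$ $(j\in\N)$ be completely positive contractions with $\Theta_j=\id$ for all even $j$. Let $T$ be the universal unital $C^*$ algebra generated by a unital image of $C$ and elements $t_j$ satisfying
\begin{equation}\label{eq:toep}
t_i^*ct_j=\delta_{ij}\Theta_j(c)\qquad(c\in C).
\end{equation}
Then $C$ embeds in $T$, $T$ is nuclear, and $\Phi(y)=\lim_nt_{2n}^*yt_{2n}$ defines a conditional expectation of $T$ onto $C$. The map $J\mapsto J\cap C$ is an order isomorphism from the ideals of $T$ onto the ideals of $C$ that are invariant under every $\Theta_j$. Its inverse is $I\mapsto\gen I$.
\end{lemma}

\begin{proof}
Let $H_j$ be the $C$-correspondence obtained from $C\odot C$ with the inner product $\langle a\otimes b,a'\otimes b'\rangle=b^*\Theta_j(a^*a')b'$. Let $H=\bigoplus_jH_j$. Representations of $H$ correspond to families satisfying \eqref{eq:toep}, with $t_j$ the image of $1\otimes1\in H_j$. So $T$ is the Toeplitz algebra of $H$. It acts faithfully on the Fock module $C\oplus H\oplus H^{\otimes2}\oplus\cdots$ \cite[Theorem 3.4]{Pim}, and it is nuclear \cite[Theorem 7.2]{Kat}. In particular, $C$ embeds in $T$. The vector $\Omega=1\in C$ is cyclic, and $\Phi(y)=\langle\Omega,y\Omega\rangle$ is a conditional expectation onto $C$.

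Suppose $y$ is in the $*$-algebra generated by $C$ and the $t_j$ with $j<2n$. By \eqref{eq:toep}, $y$ is the sum of an element of $C$ and of words that begin with some $ct_j$ or end with some $t_j^*c$, where $j<2n$. Both $\Phi$ and compression by the isometry $t_{2n}$ fix $C$ and annihilate such words. Hence $\Phi(y)=t_{2n}^*yt_{2n}$, and the limit formula follows by density.

Suppose $J$ is an ideal with $J\cap C=0$. The limit formula gives $\Phi(J)=0$. So $\langle x\Omega,yz\Omega\rangle=\Phi(x^*yz)=0$ for all $y\in J$ and $x,z\in T$, and hence $J=0$.

By \eqref{eq:toep}, $J\cap C$ is invariant for every ideal $J$. If $I$ is a proper invariant ideal of $C$, then $T/\gen I$ is the universal algebra for $C/I$ and the induced maps. Applying what we have proved to that algebra shows that $\gen I\cap C=I$, and that no larger ideal of $T$ meets $C$ in $I$. The case $I=C$ is trivial.
\end{proof}

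\section{Computability-theoretic preliminaries}\label{sec:comp}

An ideal of a c.e.\ presentation is \emph{c.e.}\ if it is generated by a computable sequence.

\begin{lemma}\label{lm:ideals}
Let $A^\#$ and $B^\#$ be c.e.\ presentations. The following hold uniformly.
\begin{enumerate}
\item For an ideal $I$ of $A$, these are equivalent: $I$ is c.e.; the relation $\norm{a+I}<r$ on rational $a$ and $r$ is c.e.; $U_I$ is a c.e.\ union of basic sets of $\Prim(A^\#)$.
\item If $\phi:A\to B$ is a computable $*$-homomorphism, then $I\mapsto\gen{\phi(I)}$ and $J\mapsto\phi^{-1}(J)$ carry c.e.\ ideals to c.e.\ ideals.
\end{enumerate}
\end{lemma}

\begin{proof}
If a computable sequence $(g_n)$ generates $I$, then $\norm{a+I}$ is the infimum of the numbers $\norm{a-\sum_lx_lg_{n_l}y_l}$ with $x_l,y_l$ rational. So the relation $\norm{a+I}<r$ is c.e.

Next, we have
\begin{equation}\label{eq:basis}
U_I=\bigcup\{U(a,r):a,r\text{ are rational and }\norm{a+I}<r\}.
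\end{equation}
The right side is contained in the left by \eqref{eq:cover}. Given $J\in U_I$, choose $y\in I$ with $\norm{y+J}=1$ and a rational $a$ with $\norm{a-y}<1/4$. Then $J\in U(a,1/2)$ and $\norm{a+I}<1/2$. This proves \eqref{eq:basis}, so the second condition implies the third. Finally, $\bigcup_nU(a_n,r_n)$ is the open set of the ideal generated by the vectors $[a_n]_{r_n}$. This proves (1).

In (2), the first assertion is immediate. The second follows from (1) and the identity $\norm{a+\phi^{-1}(J)}=\norm{\phi(a)+J}$.
\end{proof}

\begin{proposition}\label{prop:prim}
If $A^\#$ is c.e., then $\Prim(A^\#)$ is a computably locally compact presentation. It is overt if and only if $A^\#$ is computable.
\end{proposition}

\begin{proof}
It is a presentation by \eqref{eq:cover} and \eqref{eq:basis}. A finite union of basic open sets is $U_I$ for a c.e.\ ideal $I$, so the covering relation is c.e.\ by \eqref{eq:cover} and Lemma \ref{lm:ideals}. The set $U(a,r)$ is nonempty if and only if $\norm a>r$.
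\end{proof}

\begin{lemma}\label{lm:toepce}
In Lemma \ref{lm:toep}, suppose $C$ has a c.e.\ presentation in which $1$ is a special point and the $\Theta_j$ are uniformly computable. Then the special points of $C$ and the $t_j$ form a c.e.\ presentation of $T$, and $\Phi$ is computable.
\end{lemma}

\begin{proof}
We apply (F1) to the following relations: the norm bounds enumerated for $C$; the relations saying that $1$ is the unit and $\norm{t_j}\le1$; the relations $t_i^*ct_j=0$ for $i\ne j$ and rational $c$; and the relations $\norm{t_j^*ct_j-c_{j,k}}\le2^{-k}$, where $c_{j,k}$ is a rational vector computed within $2^{-k}$ of $\Theta_j(c)$. For rational $y$, we have $\Phi(y)=t_{2n}^*yt_{2n}$ as soon as $2n$ exceeds the indices of the $t_j$ occurring in $y$.
\end{proof}

Elliott's intertwining argument is effective once the two maps are computable.

\begin{lemma}\label{lm:intertwine}
Suppose $A^\#$ and $B^\#$ are c.e., and $f:A\to B$ and $g:B\to A$ are computable $*$-homomorphisms with $g\circ f\approx\id_A$ and $f\circ g\approx\id_B$. Then there is a computable isomorphism $f_\infty\approx f$.
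\end{lemma}

\begin{proof}
Set $f_0=f$. We recursively choose maps $g_n=\Ad u_n\circ g$ and $f_{n+1}=\Ad v_n\circ f$, with $u_n$ and $v_n$ rational unitaries, and increasing finite sets $F_n\subseteq A$ and $G_n\subseteq B$ of computable vectors. These sets contain the first $n$ rational vectors, and they satisfy $f_n(F_n)\subseteq G_n$ and $g_n(G_n)\subseteq F_{n+1}$. We require
\[
\norm{g_nf_n(a)-a}<2^{-n}\quad(a\in F_n),\qquad\norm{f_{n+1}g_n(b)-b}<2^{-n}\quad(b\in G_n).
\]
Suitable unitaries exist because $g\circ f_n\approx\id_A$ and $f\circ g_n\approx\id_B$, and they can be found by search. For $a\in F_n$,
\[
\norm{f_{n+1}(a)-f_n(a)}\le\norm{a-g_nf_n(a)}+\norm{f_{n+1}g_nf_n(a)-f_n(a)}<2^{1-n}.
\]
Likewise $\norm{g_{n+1}(b)-g_n(b)}<2^{1-n}$ for $b\in G_n$. So the two sequences converge pointwise to computable $*$-homomorphisms, which are mutually inverse.
\end{proof}

\section{Proof of Theorem \ref{thm:mor}}\label{sec:mor}

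Approximately unitarily equivalent maps give the same relations \eqref{eq:onideals}. For a computable map these relations are c.e., because $K(c,r)\subseteq U(d,s)$ means $\norm{c+\gen{[d]_s}}<r$. This proves one direction.

For the other, assume that $\phi$ is computable on ideals. Let $(a_i)$ and $(b_i)$ be the special points of $A^\#$ and $B^\#$. We describe $\phi$ by relations in variables $x_i$, which stand for $\phi(a_i)$, and $y_i$, which stand for $b_i$. For a polynomial $c$ in these variables, let $c^\circ\in B$ be its value under this interpretation. Let $R_B$ consist of the relations $\norm{f(y)}\le r$ for which $f$ and $r$ are rational and $\norm{f(b_0,b_1,\dots)}<r$. Let $R$ consist of the following.
\begin{enumerate}
\item[(R1)] The relations $\norm{f(x)}\le r$ for which $f$ and $r$ are rational and $\norm{f(a_0,a_1,\dots)}<r$.
\item[(R2)] Suppose $c$ and $d$ are rational $*$-polynomials, one in the $x_i$ and the other in the $y_i$. Suppose $r,s,t$ are positive rationals with $t<s$ and $K(c^\circ,r)\subseteq U(d^\circ,s)$, and let $m\in\N$. For these data we introduce a new variable $w$, compute a rational $M>0$ with $M^2>(\norm{c^\circ}+1)/(s-t)$, and include the relations
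\[
\norm w\le M,\qquad\norm{w^*[d]_tw-[c]_r}\le2^{-m}.
\]
\end{enumerate}
The data in (R2) can be enumerated because $\phi$ is computable on ideals. The other relations give computable bounds for $c$, $d$, and $w$. So by Weierstrass approximation, the last relation can be replaced by an equivalent computable sequence of polynomial relations. We do so, and $R$ becomes a c.e.\ set of the kind in (F1). By Lemma \ref{lm:witness}, $R$ has a solution in $B$ with $x_i=\phi(a_i)$ and $y_i=b_i$.

Let $D$ be the universal $C^*$ algebra generated by the $y_i$ and by two disjoint copies $(x^1,w^1)$ and $(x^2,w^2)$ of the remaining variables, subject to $R_B$ and to $R$ for each copy. The assignments $b_i\mapsto y_i$ and $a_i\mapsto x_i^j$ define $*$-homomorphisms $\beta:B\to D$ and $\phi_1,\phi_2:A\to D$.

\begin{lemma}\label{lm:sameideals}
For all $a\in A$, $\gen{\phi_1(a)}=\gen{\phi_2(a)}$.
\end{lemma}

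\begin{proof}
Let $a$ be rational, and let $0<r'<r$ be rational. Set $\delta=(r-r')/4$, and choose a rational $b\in B$ with $\norm{b-\phi(a)}<\delta$. Then
\[
K(\phi(a),r)\subseteq U(b,r-\delta)\qquad\text{and}\qquad K(b,r-2\delta)\subseteq U(\phi(a),r-3\delta).
\]
Apply (R2) for all $m$, to the first inclusion with $t=r-2\delta$ and to the second with $t=r'$. We obtain
\[
[\phi_1(a)]_r\in\gen{[\beta(b)]_{r-2\delta}}\subseteq\gen{[\phi_2(a)]_{r'}}.
\]
So for any ideal $J$ of $D$, $\norm{\phi_2(a)+J}<r'$ implies $\norm{\phi_1(a)+J}\le r$. Hence $\norm{\phi_1(a)+J}\le\norm{\phi_2(a)+J}$. By continuity this holds for all $a\in A$, and by symmetry it is an equality.
\end{proof}

We now relax the relations. For each variable $z$ other than the $y_i$, compute $M_z$ so that $\norm z\le M_z$ belongs to $R$. Let $R_n$ consist of all the bounds $\norm z\le M_z+1$, together with the first $n$ relations of $R$ with their right sides increased by $2^{-n}$. An \emph{$n$-solution} is a solution of $R_n$ in $B$ with $y_i=b_i$. Perturbing a solution of $R$ gives an $n$-solution in which the variables other than the $y_i$ take rational values, all but finitely many of them zero, and in which the inequalities are strict. So such an $n$-solution can be found by search.

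\begin{lemma}\label{lm:modulus}
From $k$ one can compute $n(k)$ with the following property. If $(\xi_i)$ and $(\xi_i')$ are the values of the $x_i$ in two $n(k)$-solutions, then some unitary $u$ over $B$ satisfies $\norm{u\xi_iu^*-\xi_i'}<2^{-k}$ for all $i\le k$.
\end{lemma}

\begin{proof}
Define $D_n$ as we defined $D$, with $R_n$ in place of $R$. Since $R_{n+1}$ implies $R_n$, and since the $R_n$ together are equivalent to $R$, $D$ is the inductive limit of the $D_n$. Hence $D\otimes\E$ is the inductive limit of the algebras $D_n\otimes\E$. By (F1) and (F3), these have uniformly c.e.\ presentations.

Search for an $n$ and a rational unitary $v$ such that
\begin{equation}\label{eq:cert}
\norm{v(x_i^1\otimes e)v^*-x_i^2\otimes e}<2^{-k}\qquad(i\le k)
\end{equation}
holds in $D_n\otimes\E$. By Lemma \ref{lm:sameideals} and Theorem \ref{thm:uniq}, the maps $a\mapsto\phi_j(a)\otimes e$ from $A$ to $D\otimes\E$ are approximately unitarily equivalent. So some rational $v$ satisfies \eqref{eq:cert} in $D\otimes\E$, and the same expression satisfies it in $D_n\otimes\E$ for large $n$. Thus the search halts. Let $n(k)$ be the $n$ that it finds.

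Two $n(k)$-solutions define a $*$-homomorphism from $D_{n(k)}$ to $B$, and hence one from $D_{n(k)}\otimes\E$ to $B\otimes\E$. Compose it with the map $\sigma_j$ of Lemma \ref{lm:absorb}. For large $j$, the image of $v$ is the required unitary.
\end{proof}

For each $k$, find a rational $n(k)$-solution, and let $(\xi^k_i)$ be its values of the $x_i$. The solution of $R$ given by $\phi$ is also an $n(k)$-solution. So by Lemma \ref{lm:modulus}, the tuple $(\xi^k_i)_{i\le k}$ is at distance less than $2^{-k}$ from a unitary conjugate of $(\phi(a_i))_{i\le k}$. We can therefore search successively for rational unitaries $u_k$ such that the vectors $\eta_i^k=u_k\xi_i^ku_k^*$ satisfy
\[
\norm{\eta^{k+1}_i-\eta^k_i}<2^{1-k}\qquad(i\le k).
\]
The limits $\eta_i=\lim_k\eta_i^k$ form a computable sequence. Moreover, $(\eta_i)_{i\le k}$ is within $2^{-k}+2^{2-k}$ of a unitary conjugate of $(\phi(a_i))_{i\le k}$. Hence some sequence of conjugates of $\phi$ converges pointwise to a $*$-homomorphism $\psi$ with $\psi(a_i)=\eta_i$. This $\psi$ is computable and $\psi\approx\phi$, which proves Theorem \ref{thm:mor}.

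\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Part (1) is Proposition \ref{prop:prim}. For part (3), let $h$ be the given homeomorphism. By Theorem \ref{thm:class}, $h$ is induced by an isomorphism $\phi$, which need not be computable. For this $\phi$, the relations \eqref{eq:onideals} read
\[
K(a,r)\subseteq h^{-1}(U(b,s)),\qquad K(b,r)\subseteq h(U(a,s)).
\]
They are c.e., because $h$ is computable and both covering relations are c.e. So $\phi$ and $\phi^{-1}$ are computable on ideals. Theorem \ref{thm:mor} gives computable maps $f\approx\phi$ and $g\approx\phi^{-1}$, and Lemma \ref{lm:intertwine} gives a computable isomorphism $f_\infty\approx\phi$. It has the same effect on ideals as $\phi$, so it induces $h$.

The rest of the section proves part (2). We reduce it to the following statement.

\begin{theorem}\label{thm:realize}
Let $Y$ be a sober space with a computably locally compact presentation in which $U_0=K_0=Y$ and every $U_a$ is nonempty. There are a c.e.\ presentation of a unital nuclear $C^*$ algebra $T$ and an order isomorphism between the open sets of $Y$ and the ideals of $T$ under which c.e.\ open sets and c.e.\ ideals correspond uniformly.
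\end{theorem}

\begin{proof}[Proof of part (2) from Theorem \ref{thm:realize}]
Given $X$, let $Y=X\cup\{\bot,\top\}$. Its open sets are $\emptyset$, $Y$, and the sets $V\cup\{\top\}$ with $V$ open in $X$. The irreducible closed sets of $Y$ are $Y$, $\{\bot\}$, and the sets $F\cup\{\bot\}$ with $F$ irreducible and closed in $X$. So $Y$ is sober. Present $Y$ by the pairs $(Y,Y)$ and $(\{\top\},\{\top\})$ and by the basic pairs of $X$ with $\top$ added to both sets. The covering relation is c.e., so Theorem \ref{thm:realize} applies.

Let $I_0\subseteq I_1$ be the c.e.\ ideals of $T$ that correspond to $\{\top\}$ and $X\cup\{\top\}$. The ideal $I_1$ is generated as a $C^*$ algebra by a computable sequence. By (F2), Lemma \ref{lm:ideals}, and (F3), the nuclear $\E$-stable algebra $A=(I_1/I_0)\otimes\E$ has a c.e.\ presentation. Its ideals correspond to the ideals of $T$ between $I_0$ and $I_1$, and so to the open sets of $X$. In both directions, the first correspondence is obtained by taking generated ideals and preimages along the computable maps
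\[
T\longleftarrow I_1\longrightarrow I_1/I_0\longrightarrow A,
\]
where the last map is $x\mapsto x\otimes e$. By Lemma \ref{lm:ideals}, the c.e.\ open sets of $X$ and of $\Prim(A^\#)$ correspond uniformly. Both spaces are sober, so the correspondence is induced by a computable homeomorphism.
\end{proof}

Fix $Y$ as in Theorem \ref{thm:realize}. We first compute a compact subset $P$ of the Hilbert cube and a map $\pi:P\to Y$. We then compute positive maps on $C(P)$ whose invariant ideals are those coming from open subsets of $Y$.

Give $[0,1]^\N$ the metric $d(z,z')=\sum_w2^{-w-1}|z(w)-z'(w)|$. Let $\Gamma_n$ be the finite part of the covering relation of $Y$ enumerated in $n$ steps, and set $\delta_n=2^{-n-2}$. By stage $n$ we will have the following data.
\begin{itemize}
\item A finite initial segment $W_n\supseteq\{0,\dots,n\}$ of $\N$. Each $w\in W_n$ has a basic pair $(O_w,L_w)$, called its \emph{guard}.
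\item A finite directed graph $G_n$, with loops allowed. Each node $p$ has a basic pair $(U_p,K_p)$, called its \emph{label}, and a rational \emph{position} in $[0,1]^\N$ that vanishes outside $W_n$.
\end{itemize}
We also write $p$ for the position of $p$, although different nodes may share a position. Set $|z-z'|_n=\max_{w\in W_n}|z(w)-z'(w)|$, and note that $d(z,z')\le|z-z'|_n+2^{-n-1}$. We maintain three conditions.
\begin{enumerate}
\item[(G1)] $K_p\subseteq\bigcup\{U_q:p\to q\}$.
\item[(G2)] If $p(w)>0$, then $K_p\subseteq O_w$.
\item[(G3)] If $p\to q$ in $G_n$, then $|p-q|_n\le\delta_n$.
\end{enumerate}
In addition, the sets $U_p$ with $p\in G_n$ will cover $Y$.

\medskip
\noindent\textbf{Stage $0$.} Let $W_0=\{0\}$, with guard $(Y,Y)$. The graph $G_0$ has one node, with a loop, label $(Y,Y)$, and position $(1,0,0,\dots)$.

\medskip
\noindent\textbf{Stage $n+1$.} We choose finitely many \emph{pieces}. A piece $v$ has a \emph{parent} $\hat v\in G_n$, a label $(U_v,K_v)$, and a guard $(O_v,L_v)$, with $K_v\subseteq O_v$ and $L_v\subseteq U_{\hat v}$. We require the following.
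\begin{enumerate}
\item[(P1)] If $(a,F)\in\Gamma_n$, if $w\in W_n$ has the $a$-th basic pair as its guard, and if $\hat v(w)>0$, then $L_v\subseteq U_i$ for some $i\in F$.
\item[(P2)] For each $p\in G_n$, $K_p\subseteq\bigcup\{U_v:p\to\hat v\}$.
\item[(P3)] If $(a,\{b\})\in\Gamma_n$, then $K_a\subseteq\bigcup\{U_v:L_v\subseteq U_b\}$.
\end{enumerate}
To see that such pieces exist, let $q\in G_n$, let $x\in U_q$, and let $V$ be an open neighborhood of $x$. Consider the finitely many triples $(a,F,w)$ as in (P1) with $q(w)>0$. For each of them, (G2) gives $x\in O_w\subseteq K_a$, so $x\in U_i$ for some $i\in F$. Intersect these sets $U_i$ with $U_q$ and $V$. Inside the intersection choose a guard around $x$, and inside the guard choose a label around $x$. This gives a piece $v$ with parent $q$ that satisfies (P1) and has $x\in U_v$ and $L_v\subseteq V$. By compactness, finitely many such pieces achieve (P2) and (P3). Here we use (G1) for (P2), and for (P3) we use that the $U_q$ cover $Y$. All requirements are witnessed by finitely many instances of the covering relation, so a search finds the pieces. By (P2), the sets $U_v$ cover $Y$.

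Identify the pieces with the next unused natural numbers, and add them to $W_n$ to form $W_{n+1}$. Also make each piece $v$ a node. Its position is that of $\hat v$ with the $v$-th coordinate changed to $1$. Put $v\to v'$ when $\hat v\to\hat v'$. Since $K_v\subseteq O_v\subseteq K_{\hat v}$, this graph satisfies (G2), and it satisfies (G1) by (P2).

Next we \emph{subdivide} the graph. For each node $p$, the set $O(p)=\bigcap_{p(w)>0}O_w$ is an open neighborhood of $K_p$. By (G1) and compactness, we can find finitely many pairs $(q,a)$ such that $p\to q$, $K_a\subseteq O(p)\cap U_q$, and the sets $U_a$ cover $K_p$. For each pair, add a node $m$ with label $(U_a,K_a)$ and position $(p+q)/2$, and add edges $p\to m\to q$. Then delete the old edges. Condition (G1) clearly persists. So does (G2): if $m(w)>0$, then $p(w)>0$ or $q(w)>0$, and $K_m\subseteq O(p)\cap K_q$. Subdivision halves the bound on the lengths of edges. Let $G_{n+1}$ be the result of $n+3$ subdivisions. Then (G3) holds, and the stage is complete.

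\medskip
Every node of $G_{n+1}$ lies on a segment between two pieces whose parents are equal or joined by an edge. For $p\in G_n$, let $S(p)\subseteq G_{n+1}$ be the set of pieces $v$ with $p\to\hat v$. We record four consequences of the construction.
\begin{enumerate}
\item[(C1)] For $q\in G_k$ and $n<k$, the coordinates $q(v)$ with $v\in W_{n+1}\setminus W_n$ have sum $1$.
\item[(C2)] If $q\in G_{n+1}$, $v\in W_{n+1}\setminus W_n$, and $q(v)>0$, then $|q-\hat v|_n\le\delta_n$.
\item[(C3)] If $q\in G_{n+1}$, $w\in W_n$, and $q(w)>0$, then some $p\in G_n$ has $p(w)>0$ and $|q-p|_n\le\delta_n$.
\item[(C4)] For $p\in G_n$, the sets $U_q$ with $q\in S(p)$ cover $K_p$. Each such $q$ has $|q-p|_n\le\delta_n$, and so $d(q,p)\le2^{-n}$.
\end{enumerate}
Labels are nonempty, so $S(p)\ne\emptyset$. By (C1), (C2), and (C4), the Hausdorff distance between $G_n$ and $G_{n+1}$ is at most $2^{-n}$. Let $P$ be the Hausdorff limit of the $G_n$. Present $C(P)$ by $1$ and the coordinate functions $\zeta_w$. A rational polynomial $f$ in the coordinates has a computable Lipschitz constant, and its norm on $P$ is the limit of $\max_{p\in G_n}|f(p)|$. So this presentation is computable.

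\begin{lemma}\label{lm:pi}
There is a continuous map $\pi:P\to Y$ such that, for every open $V\subseteq Y$,
\begin{equation}\label{eq:pi}
\pi^{-1}(V)=\{z\in P:\ z(w)>0\text{ for some }w\text{ with }L_w\subseteq V\}.
\end{equation}
It has the following properties.
\begin{enumerate}
\item For all $z\in P$ and $n\in\N$, some $p\in G_n$ satisfies $\pi(z)\in U_p$ and $d(z,p)\le2^{-n}$.
\item If $V$ and $V'$ are open and $\pi^{-1}(V)\subseteq\pi^{-1}(V')$, then $V\subseteq V'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z=\lim_kq_k$ with $q_k\in G_k$. By (C1), for each $n$ we can choose $v_n\in W_{n+1}\setminus W_n$ with $z(v_n)>0$. For large $k$ we have $q_k(v_n)>0$. Repeated use of (C3) then gives a node $q\in G_{n+1}$ with $q(v_n)>0$ and $|q_k-q|_{n+1}\le\sum_{j>n}\delta_j=\delta_n$. By (C2), and on letting $k\to\infty$,
\begin{equation}\label{eq:near}
|z-\hat v_n|_n\le2\delta_n .
\end{equation}
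So if $z(w)>0$, then $\hat v_n(w)>0$ for all large $n$. By (G2), $L_{v_n}\subseteq K_{\hat v_n}\subseteq L_w$ for all large $n$.

Let $\mathcal F_z$ be the family of open sets that contain $L_w$ for some $w$ with $z(w)>0$. By the previous paragraph, and since guards are nonempty, $\mathcal F_z$ is a proper filter. We claim that it is completely prime. Suppose $z(w)>0$ and $L_w=K_a\subseteq\bigcup_\alpha V_\alpha$, where $a$ is the index of the guard of $w$ and the $V_\alpha$ are open. There is a finite $F$ such that $K_a\subseteq\bigcup_{i\in F}U_i$ and each of these $U_i$ lies in some $V_\alpha$. For large $n$ we have $(a,F)\in\Gamma_n$ and $\hat v_n(w)>0$. By (P1), $L_{v_n}$ lies in some $V_\alpha$, which proves the claim. Since $Y$ is sober, $\mathcal F_z$ is the neighborhood filter of a unique point $\pi(z)$. This gives \eqref{eq:pi}, and hence continuity.

For (1), take $p=\hat v_n$. Then $L_{v_n}\subseteq U_p$, and $d(z,p)\le2^{-n}$ by \eqref{eq:near}.

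For (2), let $x\in V$. Choose $a$ and $b$ with $x\in K_a\subseteq U_b\subseteq V$. For large $n$, (P3) gives a piece $v\in G_{n+1}$ with $x\in U_v$ and $L_v\subseteq V$. Set $p_{n+1}=v$, and use (C4) to choose successive nodes $p_{k+1}\in S(p_k)$ with $x\in U_{p_{k+1}}$. They converge to a point $z\in P$, and $z(v)\ge1-\sum_{k>n}\delta_k>0$. So $\pi(z)\in V$, and therefore $\pi(z)\in V'$. Choose $w$ with $z(w)>0$ and $L_w\subseteq V'$. For large $k$ we have $p_k(w)>0$, so $x\in K_{p_k}\subseteq O_w\subseteq V'$ by (G2).
\end{proof}

For a basic open set $U_a$, the set $\{w:L_w\subseteq U_a\}$ is c.e., and it is nonempty by Lemma \ref{lm:pi}(2). Enumerate it as $(w_s)$, and set $g_a=\sum_s2^{-s-1}\zeta_{w_s}$. Then $g_a$ is a computable vector of $C(P)$, $0\le g_a\le1$, and $g_a$ is positive exactly on $\pi^{-1}(U_a)$. For a node $p$, let $g_p$ be this function for the label of $p$.

The next lemma replaces Michael's selection theorem by a random walk through the graphs. For $p\in G_n$, let $B_p=\{z\in P:d(z,p)\le2^{1-n}\}$.

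\begin{lemma}\label{lm:kernel}
For each node $p$ there are positive measures $\mu_{p,y}$ $(y\in P)$ with the following properties.
\begin{enumerate}
\item $\mu_{p,y}$ has total mass $g_p(y)$ and is supported in $B_p$.
\item If $V\subseteq Y$ is open and $\pi(y)\notin V$, then $\mu_{p,y}(\pi^{-1}(V))=0$.
\item The formula $\Theta_p(f)(y)=\int f\,d\mu_{p,y}$ defines a completely positive contraction on $C(P)$ that is computable uniformly in $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p\in G_n$. A \emph{path} is a sequence $\sigma=(p_n,\dots,p_k)$ with $p_n=p$ and $p_{j+1}\in S(p_j)$. Write $\ell(\sigma)=p_k$ and $H_\sigma=\sum_{q\in S(p_k)}g_q$. We define functions $h_\sigma\ge0$ on $P$ that vanish wherever $g_{\ell(\sigma)}$ does. Set $h_{(p)}=g_p$. Given $h_\sigma$, (C4) shows that $H_\sigma>0$ wherever $h_\sigma>0$. For $q\in S(\ell(\sigma))$, set
\[
h_{\sigma q}=h_\sigma g_q/H_\sigma ,
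\]
with value $0$ where $H_\sigma=0$. Then $\sum_qh_{\sigma q}=h_\sigma$.

By induction, each $h_\sigma$ is continuous and uniformly computable. Indeed, for rational $\epsilon>0$, the computable vector $h_\sigma g_q/(H_\sigma+\epsilon)$ differs from $h_{\sigma q}$ by at most $\epsilon h_\sigma/(H_\sigma+\epsilon)$. These bounds are computable vectors that decrease pointwise to $0$ as $\epsilon\to0$. By Dini's theorem they do so uniformly, so we can search for an $\epsilon$ that gives any required precision.

Let $\mu^k_{p,y}$ be the measure on $[0,1]^\N$ that puts mass $h_\sigma(y)$ at $\ell(\sigma)$ for each path $\sigma$ ending in $G_k$. Its total mass is $g_p(y)$. If $f$ has Lipschitz constant $\Lambda$, then by (C4),
\[
\Big|\int f\,d\mu^{k+1}_{p,y}-\int f\,d\mu^k_{p,y}\Big|\le\Lambda2^{-k}.
\]
So these measures converge weak$^*$ to a measure $\mu_{p,y}$, and (1) holds. For a rational polynomial $f$, the computable vectors $\sum_\sigma f(\ell(\sigma))h_\sigma$ converge to $\Theta_p(f)$ at a computable rate. Positive maps on $C(P)$ are completely positive, so (3) follows.

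Finally, suppose $\pi(y)\notin V$ and $L_w\subseteq V$. By (G2), every node $q$ with $q(w)>0$ has $U_q\subseteq V$, so $g_q(y)=0$. Hence $\int\zeta_w\,d\mu^k_{p,y}=0$ for all $k$, and so $\int\zeta_w\,d\mu_{p,y}=0$. Now (2) follows from \eqref{eq:pi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:realize}]
We claim that an ideal $C_0(Z)$ of $C(P)$ is invariant under every $\Theta_p$ if and only if $Z=\pi^{-1}(V)$ for some open $V\subseteq Y$. Such ideals are invariant by Lemma \ref{lm:kernel}(2). Conversely, suppose $C_0(Z)$ is invariant, and set
\begin{equation}\label{eq:VZ}
V=\bigcup\{U_p:p\text{ is a node and }B_p\subseteq Z\}.
\end{equation}
Since $Z$ is open, Lemma \ref{lm:pi}(1) gives $Z\subseteq\pi^{-1}(V)$. Now suppose $\pi(y)\in U_p$ and $B_p\subseteq Z$. Then $\mu_{p,y}$ is a nonzero measure supported in $Z$. Take $f\in C_0(Z)$ strictly positive on $Z$. Then $\Theta_p(f)(y)>0$, and $\Theta_p(f)\in C_0(Z)$, so $y\in Z$. This proves the claim.

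Interleave the $\Theta_p$ with the identity map, and let $T$ be the algebra given by Lemmas \ref{lm:toep} and \ref{lm:toepce} for $C=C(P)$. By the claim and Lemma \ref{lm:pi}(2), the map $V\mapsto\gen{C_0(\pi^{-1}(V))}$ is an order isomorphism from the open sets of $Y$ onto the ideals of $T$. It sends $U_a$ to $\gen{g_a}$, so it uniformly sends c.e.\ open sets to c.e.\ ideals.

Conversely, let $J$ be a c.e.\ ideal of $T$. By Lemma \ref{lm:ideals}, $J\cap C(P)=C_0(Z)$ is a c.e.\ ideal of $C(P)$. For $p\in G_n$, the function $f_p=(2^{2-n}-d(\cdot,p))_+$ is a computable vector. We have $B_p\subseteq Z$ if and only if $\norm{f_p+C_0(Z)}<2^{1-n}$, which is a c.e.\ condition. So \eqref{eq:VZ} enumerates the open set that corresponds to $J$.
\end{proof}

\section{Applications and extensions}\label{sec:appl}

Theorems \ref{thm:main} and \ref{thm:class} give the following at once.

\begin{corollary}\label{cor:range}
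A space is homeomorphic to the primitive ideal space of a computably presentable $C^*$ algebra if and only if it is sober and has an overt, computably locally compact presentation. A nuclear $\E$-stable $C^*$ algebra is computably presentable if and only if its primitive ideal space has such a presentation.
\end{corollary}

Even among compact metrizable spaces, noncommutative algebras reach further than commutative ones.

\begin{corollary}\label{cor:stone}
There is a compact metrizable space $X$ such that $C(X)\otimes\E$ is computably presentable and $C(X)$ is not.
\end{corollary}

\begin{proof}
Feiner \cite{Fei} constructed a c.e.\ presented Boolean algebra with no computable copy. Its Stone space is a set $X=\bigcap_tX_t\subseteq2^\N$, where $(X_t)$ is a computable decreasing sequence of nonempty clopen sets. By \cite{HMN}, $X$ has no computable presentation as a Polish space. So by \cite[Theorem 1.1]{BEF}, $C(X)$ is not computably presentable.

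For a binary string $\sigma$, let $\sigma_t$ be its longest initial segment whose cylinder $[\sigma_t]$ meets $X_t$. These segments stabilize to some $\sigma_\infty$. The nonempty clopen sets $U_\sigma=K_\sigma=[\sigma_\infty]\cap X$ form an overt presentation of $X$. Consider the decidable condition
\begin{equation}\label{eq:stone}
[\sigma_t]\cap X_t\subseteq\bigcup_{\tau\in F}[\tau_t].
\end{equation}
We claim that it passes from $t$ to $t+1$. This is clear if $\sigma_{t+1}=\sigma_t$. Otherwise, choose $\tau\in F$ with $\tau_t$ comparable to $\sigma_t$. Either $\tau_t$ is an initial segment of $\sigma_{t+1}$, or $\tau_t$ extends the immediate successor of $\sigma_{t+1}$ along $\sigma_t$. In the second case, the cylinder of that successor misses $X_{t+1}$, so $\tau_{t+1}=\sigma_{t+1}$. In both cases $[\sigma_{t+1}]\subseteq[\tau_{t+1}]$, which proves the claim.

By the claim and compactness, $K_\sigma\subseteq\bigcup_{\tau\in F}U_\tau$ if and only if \eqref{eq:stone} holds for some $t$. So the presentation is computably locally compact, and Corollary \ref{cor:range} applies.
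\end{proof}

We turn to Kirchberg's theorem that every separable exact $C^*$ algebra embeds into $\Ot$ \cite{KP}. In the language of \cite{EffNuc}, the next result shows that every computable presentation of a unital nuclear algebra is effectively Kirchberg nuclear.

\begin{theorem}\label{thm:embed}
Every computable presentation $A^\#$ of a nuclear $C^*$ algebra embeds computably into $\E$. If $A$ is unital and nonzero, then there is a computable unital embedding of $A^\#$ into $\Ot$ with a computable conditional expectation onto its range.
\end{theorem}

\begin{proof}
Let $\phi:A\to\E$ be any embedding. Since $\Prim(\E)$ is a point, $K(c,r)\subseteq U(d,s)$ holds if and only if $\norm c<r$ or $\norm d>s$. Both presentations are computable and $\phi$ is isometric, so $\phi$ is computable on ideals. Theorem \ref{thm:mor} gives a computable $\psi\approx\phi$, which is again an embedding.

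Suppose $A$ is unital and nonzero. The unit is computable: it equals $g(a^*a)$ for a rational $a$ close to $1$ and a computable $g$ with $g(0)=0$ that is $1$ near $1$. So we may add it to the special points. The formula $\omega_0(s_\mu s_\nu^*)=\delta_{\mu\nu}2^{-|\mu|}$ defines a computable faithful state on $\Ot$. Tensor it with the state $\sum_i2^{-i-1}x_{ii}$ on $\K$, compose with $\psi$, and normalize. The result is a computable faithful state $\omega$ on $A$.

Apply Lemmas \ref{lm:toep} and \ref{lm:toepce} with $C=A$ and with $\Theta_j=\omega(\cdot)1$ for odd $j$. Every nonzero invariant ideal of $A$ contains $1$, so $T$ is simple. By (F1), $T\otimes\E$ is computable. Thus $T\otimes\E$ and $\E$ both induce overt presentations of the one-point space, and these are computably homeomorphic. Theorem \ref{thm:main}(3) gives a computable isomorphism $\theta:T\otimes\E\to\E$.

We may assume that $\theta(1\otimes e)=e$. Indeed, by Theorem \ref{thm:uniq} with domain $\C$, some rational unitary conjugates $\theta(1\otimes e)$ to a projection $q$ with $\norm{q-e}<1/2$. The computable unitary $z|z|^{-1}$, where $z=eq+(1-e)(1-q)$, then conjugates $q$ to $e$. So $\theta$ restricts to a computable isomorphism $\theta_0:T\otimes\Ot\to\Ot$. The required embedding is $\iota(a)=\theta_0(a\otimes1)$, and the expectation is $\iota\circ(\Phi\otimes\omega_0)\circ\theta_0^{-1}$.
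\end{proof}

Classically, Theorem \ref{thm:uniq} and the embedding theorem hold for exact domains. Theorems \ref{thm:mor} and \ref{thm:embed} do not.

\begin{proposition}\label{prop:exact}
There is a computable presentation of an exact $C^*$ algebra that has no computable embedding into any c.e.\ presentation of a nuclear $C^*$ algebra.
\end{proposition}

\begin{proof}
Let $\lambda$ be the regular representation of the free group $\mathbb F_3$ on $\gamma_1,\gamma_2,\gamma_3$, and enumerate $\Q(i)[\mathbb F_3]$ as $(f_j)$. Haagerup's inequality \cite{Haa} gives $\norm f_2\le\norm{\lambda(f)}\le(l+1)^2\norm f_2$ when $f$ is supported on words of length at most $l$. Applying it to the powers of $f_j^*f_j$ shows that $\norm{\lambda(f_j)}$ is computable uniformly in $j$.

By \cite[Theorem 8.2]{HT}, for each $s$ there is a finite-dimensional unitary representation $\rho_s$ of $\mathbb F_3$ with $\big|\norm{\rho_s(f_j)}-\norm{\lambda(f_j)}\big|<2^{-s}$ for all $j\le s$. We can find one by searching through unitary matrices over $\Q(i)$. Let $\tau_m=\rho_s$ if $m$ enters the halting set at stage $s$, and let $\tau_m=\lambda$ if it never does. Then $\norm{\tau_m(f_j)}$ is computable uniformly in $m$ and $j$: if $m$ has not entered by stage $s\ge j$, this number is within $2^{-s}$ of $\norm{\lambda(f_j)}$.

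Let $A$ be the $c_0$-sum of the algebras $C^*(\tau_m(\mathbb F_3))$, presented by the elements $\tau_m(\gamma_i)$. The presentation is computable. Each summand is finite-dimensional or equal to $C^*_r(\mathbb F_3)$, so $A$ is exact.

Let $c_m$ be the norm of $\sum_{i}\tau_m(\gamma_i)\otimes\gamma_i$ in $A\otimes_{\min}C^*(\mathbb F_3)$. If $\tau_m=\lambda$, then $c_m=\norm{\sum_i\lambda(\gamma_i)}=2\sqrt2$, by Fell's absorption principle and \cite{AO}. If $\tau_m$ is finite-dimensional, then $c_m=3$, because $\tau_m\otimes\overline{\tau_m}$ has an invariant vector. Suppose $A$ embeds computably into a c.e.\ presentation of a nuclear algebra $B$. Then $c_m$ is the norm of a uniformly computable vector of $B\otimes_{\min}C^*(\mathbb F_3)=B\otimes_{\max}C^*(\mathbb F_3)$. By (F1) and (F3), the set $\{m:c_m<3\}$ is c.e. But it is the complement of the halting set.
\end{proof}

Finally, we note that the proofs of Theorems \ref{thm:main} and \ref{thm:mor} consult only the enumerations named in their hypotheses. Noncomputable objects, such as the isomorphism in Theorem \ref{thm:class} and the maps in Lemma \ref{lm:absorb}, serve only to show that searches halt and that their output is correct. Both theorems are therefore uniform in indices and hold relative to any oracle.

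\section{Conclusion}\label{sec:concl}

The computable duality of \cite{BEF} has a noncommutative counterpart, with locally compact sober spaces in place of compact metrizable ones. Upper bounds on norms correspond to the covering relation, and lower bounds correspond to overtness. For nuclear $\E$-stable algebras, these data determine the presentation up to computable isomorphism.

Two questions remain open. Proposition \ref{prop:exact} concerns a particular presentation, and it leaves room for a better presentation of the same algebra.

\begin{question}
Is every computably presentable exact $C^*$ algebra isomorphic to a subalgebra of $\Ot$ generated by a computable sequence?
\end{question}

Corollary \ref{cor:stone} shows that the two dualities select different classes of compact metrizable spaces.

\begin{question}
Is there a description, in terms of metrics, of the compact metrizable spaces that have an overt, computably locally compact presentation?
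\end{question}

\end{document}
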